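\documentclass[12pt,oneside]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\a{\alpha}
\def\e{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\om{\omega}
\def\n{\mathfrak n}
\def\s{\mathbf s}
\def\u{\mathbf u}
\def\B{\mathcal B}
\def\F{\mathcal F}
\def\I{\mathcal I}
\def\Q{\mathcal Q}
\def\U{\mathcal U}
\def\LL{\mathsf L}
\def\RR{\mathsf R}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Totally nonsymplectic actions with one hyperbolic element]
{On the classification of totally nonsymplectic $\Z^k$ actions with one hyperbolic element}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth actions of $\Z^k$, $k\ge2$, that preserve a basic hyperbolic set of one of their elements. We show that if the measure of maximal entropy is totally nonsymplectic, then the basic set is an infranilmanifold and the action on it is topologically conjugate to an affine one. For a transitive Anosov element the conjugacy is smooth. This proves the Katok--Spatzier conjecture for such actions on an arbitrary compact manifold, with no invariant volume and no assumption on the other elements.
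\end{abstract}

\maketitle

\section{Introduction}

The Katok--Spatzier conjecture predicts that an irreducible smooth action of $\Z^k$, $k\ge2$, containing an Anosov diffeomorphism is smoothly conjugate to an affine action on an infranilmanifold. When the manifold is known to be an infranilmanifold, this is a theorem of Rodriguez Hertz and Wang \cite{RHW}, which builds on work of Fisher, Kalinin and Spatzier \cite{FKS}. In that case the Franks--Manning conjugacy provides the model. On an arbitrary manifold the model has to be constructed from the dynamics.

The first such construction, for Cartan actions, is due to Kalinin and Spatzier \cite{KSp}. Kalinin and Sadovskaya treated totally nonsymplectic actions that are uniformly quasiconformal on the coarse Lyapunov distributions, assuming either joint integrability \cite{KS1} or the absence of resonances \cite{KS2}. Damjanovi\'c and Xu \cite{DX} removed quasiconformality, keeping joint integrability, non-resonance or a pinching condition. Spatzier and Vinhage \cite{SV} classified totally Cartan actions, and with Damjanovi\'c and Xu \cite{DSVX} they extended the method to actions with invariant leafwise conformal structures.

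All of these results assume that every Weyl chamber contains an Anosov element. This makes the coarse Lyapunov foliations continuous. With a single Anosov element they are only measurable and depend on an invariant measure. In such a nonuniform setting Katok and Rodriguez Hertz \cite{KRH} obtained a measurable algebraic model for actions of maximal rank. For lattices in higher rank simple Lie groups, where cocycle superrigidity is available, Lee and Maldonado \cite{LM} recently classified volume preserving actions with one Anosov element.

We work with one hyperbolic element and one measure. A class of positively proportional Lyapunov functionals of an ergodic measure $\mu$ will be called \emph{essential} if the conditional measures of $\mu$ on its coarse Lyapunov foliation are not point masses. We say that $\mu$ is \emph{totally nonsymplectic} (TNS) if no two essential classes are negatively proportional. This is weaker than the usual definition \cite{KNT}, which forbids all negatively proportional functionals. The measure of maximal entropy and the SRB measure of a transitive Anosov diffeomorphism are unique, so every commuting diffeomorphism preserves them.

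\begin{theorem}\label{main}
Let $\a$ be a $C^\infty$ action of $\Z^k$, $k\ge2$, on a compact connected manifold $M$. Suppose that
\begin{enumerate}
\item some element $f$ of $\a$ is a transitive Anosov diffeomorphism;
\item the measure of maximal entropy of $f$, or its SRB measure, is TNS.
\end{enumerate}
Then $\a$ is $C^\infty$ conjugate to an action by affine automorphisms of an infranilmanifold.
\end{theorem}

In particular, such an action preserves a smooth volume and has Anosov elements in all Weyl chambers. Resonances, Jordan blocks and proportional exponents are allowed, so nonabelian nilmanifolds occur. The classification theorems for $\Z^k$ actions in \cite{KS2,DX} concern special cases of (1) and (2).

Theorem \ref{main} follows from a statement in which even the manifold structure of the phase space is part of the conclusion. By a \emph{basic set} of $f$ we mean a compact locally maximal hyperbolic set on which $f$ is topologically mixing. A \emph{Gibbs measure} is the equilibrium state of a H\"older potential.

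\begin{theorem}\label{basic}
Let $\a$ be a $C^\infty$ action of $\Z^k$, $k\ge2$, on a compact manifold $M$, and let $\La$ be an $\a$-invariant set which is a basic set of some element $f$. Suppose that some $\a$-invariant Gibbs measure $\mu$ of $f|_\La$, for example the measure of maximal entropy, is TNS. Then $\La$ is a point or is homeomorphic to an infranilmanifold, and $\a|_\La$ is topologically conjugate to an affine action without rank one factors.
\end{theorem}

Thus horseshoes, solenoids and other fractal basic sets do not occur in TNS actions. If all ergodic measures of an action are TNS, then the nonwandering set of any Axiom A element is a finite union of points and infranilmanifolds. This follows by applying the theorem to a finite index subgroup.

The theorems do not settle the whole conjecture. They do not cover pairs of opposite essential classes, and we do not prove that the Anosov element is automatically transitive.

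In Section \ref{prelim} we set up normal forms and leafwise measures. Section \ref{proofs} begins with an outline and contains the proofs of both theorems.

\section{Preliminaries}\label{prelim}

From now on we are in the setting of Theorem \ref{basic}. We write $nx$ for $\a(n)x$ and let $f=\a(n_0)$.

\subsection{Lyapunov functionals and arcs}

No Lyapunov functional of $\mu$ vanishes at $n_0$. If $m\in\Z^k$ avoids finitely many hyperplanes, then nonproportional functionals stay nonproportional on the plane spanned by $n_0$ and $m$. Restricting $\a$ to the group generated by $n_0$ and $m$ changes neither the coarse Lyapunov foliations nor the hypothesis. So we assume that $k=2$ until Section \ref{end}.

A \emph{class} is a maximal set of positively proportional functionals. We denote it by its shortest member $\la$. An \emph{arc} $S$ is the set of all classes, or of all functionals, lying in a closed convex cone that contains no line. We write $\langle S\rangle$ for the cone spanned by $S$, and put
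$$C_S=\{n\in\R^2:\ \chi(n)<0 \text{ for all }\chi\in S\}.$$
A class is \emph{extreme} in $S$ if it lies on a boundary ray of $\langle S\rangle$.

An element $a$ is \emph{regular} if no functional vanishes on it. Then $S_a=\{\chi:\chi(a)<0\}$ is an arc, and we put $\s=S_{n_0}$ and $\u=S_{-n_0}$. For a class $\la$, the classes on the two sides of the line $\R\la$ form arcs $V^+$ and $V^-$. The sets $V^\pm\cup\la$ are arcs in which $\la$ is extreme.

\subsection{Jets}

Let $J^r_x$ be the algebra of $r$-jets of functions at $x$, and let $n_*\phi=\phi\circ\a(-n)$. The Multiplicative Ergodic Theorem for $\Z^2$ \cite[Theorem 2.4, Proposition 2.6]{BRW} gives, on an invariant set $X\subset\La$ of full measure, splittings $J^r_x=\bigoplus_\om J^{r,\om}_x$ with projections $\pr^\om_x$ such that $\|\pr_x^\om\|\le K(x)$ and
\begin{equation}\label{osel}
K(x)^{-1}e^{-\om(n)-\e|n|}|\phi|\le|n_*\phi|\le K(x)e^{-\om(n)+\e|n|}|\phi|,\qquad \phi\in J_x^{r,\om}.
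\end{equation}
The \emph{weights} $\om$ are sums of at most $r$ Lyapunov functionals, and $J^r_x$ is a graded algebra.

Here and below $K\ge1$ denotes a measurable function with $K(nx)\le e^{\e|n|}K(x)$. The number $\e>0$ can be taken arbitrarily small, and $K$ may change from line to line. We write $A(n)\lesssim B(n)$ if $A(n)\le C_\e e^{\e|n|}B(n)$ for every $\e>0$. We shrink $X$ countably many times and call its points \emph{typical}.

We will often use two consequences of \eqref{osel}. Every measurable invariant subbundle is graded. If a nonzero linear map between weight spaces lowers the weight by $\sigma$, then conjugation by $n_*$ multiplies its norm by $e^{\sigma(n)}$, up to subexponential factors. In particular, a graded map whose conjugates decay exponentially is zero.

For nearby points let $I=I_{x,y}:J^r_x\to J^r_y$ be the algebra isomorphism given by exponential charts and Riemannian parallel translation. The next lemma is well known, cf.\ \cite{ABF}.

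\begin{lemma}\label{holder}
There is $\theta=\theta(r)>0$ such that
$\|\pr^\om_yI-I\pr^\om_x\|\le K(x)K(y)\,d(x,y)^\theta$ for nearby typical points $x,y$.
\end{lemma}

\begin{proof}
Let $\phi\in J^{r,\om}_x$ be a unit vector. The action and the cocycle are Lipschitz, so there is $c>0$ with $|n_*I\phi-In_*\phi|\le e^{-\om(n)}$ whenever $|n|\le c\,|\log d(x,y)|$. For $\om'\ne\om$ take such an $n$, of about the largest allowed size, with $(\om-\om')(n)\ge c'|n|$. By \eqref{osel} at $x$ and at $y$, the $\om'$-component of $I\phi$ has norm at most $K(x)K(y)e^{-(c'-2\e)|n|}$.
\end{proof}

\subsection{Normal forms}

For an arc $S$, let $W^S(x)$ be the set of endpoints of $C^1$ paths from $x$ whose images under $\a(jn)$ have exponentially decaying length, for every $n\in C_S\cap\Z^2$. If $S=\la$, this is the coarse Lyapunov manifold.

Let $\I^S_x\subset J^r_x$ be the ideal generated by the weight spaces with $\om\notin\langle S\rangle$. The space $A^{S,\om}_x=(J^r_x/\I^S_x)^\om$ does not depend on $r$ once $r$ is large. The sum $A^S_x=\bigoplus_\om A^{S,\om}_x$ is a polynomial algebra on homogeneous generators $z_i$, whose weights are the functionals of $S$ with their multiplicities. For $\phi\in J^r_x$, let $[\phi]$ be its Taylor polynomial in the exponential chart.

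The following is a form of the theory of nonstationary normal forms \cite{GK,KS3,Me}. We include a proof because we need estimates for the whole action.

\begin{proposition}\label{nf}
For typical $x$, the set $W^S(x)$ is an injectively immersed $C^\infty$ manifold, and $\I^S_x$ is the ideal of jets vanishing on it. The elements $\phi\in A^S_x$ extend to smooth functions $\hat\phi$ on $W^S(x)$, with the following properties.

{\rm(a)} The extension is an algebra homomorphism commuting with the action, and the generators give a diffeomorphism $W^S(x)\to\R^d$. If $S'\subset S$, then $W^{S'}(x)$ is the zero set of the generators with weights outside $S'$, and extension commutes with restriction.

{\rm(b)} On the ball of radius $1/K(x)$ in $W^S(x)$ this chart is $K(x)$-bi-Lipschitz. If $\phi\in J^{r,\om}_x$ and $r$ is large in terms of $\om$, then on this ball $\hat\phi-[\phi]$ has zero $r$-jet at $x$ and $C^{r+1}$ norm at most $K(x)|\phi|$.

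{\rm(c)} If $y\in W^S(x)$ and $n\to\infty$ in a closed subcone of $C_S$, then the leaf distance satisfies $d(nx,ny)\lesssim\exp\max_{\chi\in S}\chi(n)$.
\end{proposition}

\begin{proof}
First let $S=S_a$, and let $W$ be the Pesin stable manifold of $a$ through $x$. Fix $m$. The manifold $W$ contains a graph of radius $1/K(x)$ and $C^m$ norm at most $K(x)$, on which the derivatives of $\a(ja)$ up to order $m$ are at most $K(x)e^{-cj}$, with $c=c(a)>0$; see \cite{BP}. These constants are powers of the function in \eqref{osel}. The ideal of jets vanishing on $W$ is invariant, hence graded, and its quotient has weights in $\langle S\rangle$. So it contains $\I^S_x$, and the two ideals are equal by dimension.

For $\phi\in J^{r,\om}_x$ with $(r+1)c>|\om(a)|$ put
$$\hat\phi(y)=\lim_{j\to\infty}[(ja)_*\phi](ja\,y),\qquad y\in W .$$
The difference of consecutive terms is $\psi_j\circ\a(ja)$, where $\psi_j$ vanishes to order $r$ at $ja\,x$ and has $C^m$ norm $\lesssim e^{j|\om(a)|}$. So this difference has $C^m$ norm $\lesssim e^{j(|\om(a)|-(r+1)c)}$. Hence the limit exists in $C^\infty$ and satisfies the estimate in (b). By the same bound, the limit is unchanged if the Taylor polynomials are modified by terms of comparable size vanishing to order $r$ along the leaf. It follows that $\hat\phi$ depends only on the class of $\phi$ in $A^S_x$, and that the extension is multiplicative and commutes with the action.

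The inverse function theorem gives the bi-Lipschitz chart in (b). In these coordinates $\a(n)$ is a graded polynomial isomorphism, and by \eqref{osel} the coordinates of weight $\chi$ of $ny$ are $\lesssim e^{\chi(n)}$. Iteration of $a$ brings any compact subset of $W$, or of $\R^d$, into the local chart. So the chart is a global diffeomorphism.

Let $S'\subset S$. The coordinate estimate shows that the zero set in (a) lies in $W^{S'}(x)$ and satisfies (c) for $S'$. Conversely, let $y\in W^{S'}(x)$. The defining path lies in $W$, and $jn\,y$ enters the local chart at $jn\,x$ for every $n\in C_{S'}\cap\Z^2$. If $\chi\in S\setminus S'$, choose such an $n$ with $\chi(n)>0$. Then all functions in $A^{S,\chi}_x$ must vanish at $y$. This identifies $W^{S'}(x)$, and in particular gives $W^S(x)=W$.

Every arc $S'$ lies in some $S_a$, and we define the functions on $W^{S'}(x)$ by restriction. They do not depend on $a$: by (c) and the same telescoping, $\hat\phi(y)=\lim\,[n_*\phi](ny)$ as $n\to\infty$ in any closed subcone of $C_{S'}$, if $r$ is large.
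\end{proof}

We now drop the hats and regard $A^S_x$ as an algebra of functions. Multiplication by $e^{\om(t)}$ on $A_x^{S,\om}$, $t\in\R^2$, defines diffeomorphisms $\delta_t$ of $W^S(x)$, which are contractions for $t\in C_S$. A smooth map that commutes with the $\delta_t$, between graded spaces with weights in $S$, is polynomial. If its differential at the origin is injective, it is a closed embedding. If the differential is bijective, the map has a polynomial inverse.

\subsection{Transport along the leaves}

\begin{proposition}\label{transport}
For typical $x,y$ on one leaf of $W^S$ there is a graded algebra isomorphism $P_{x,y}:J^r_x\to J^r_y$ such that
\begin{equation}\label{Pest}
\|P_{nx,ny}-I\|\lesssim\exp\big(\theta\max_{\chi\in S}\chi(n)\big)
\end{equation}
as $n\to\infty$ in a closed subcone of $C_S$. These maps commute with the action and satisfy $P_{y,z}P_{x,y}=P_{x,z}$. They are compatible with lowering $r$ and do not change when $S$ is enlarged.
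\end{proposition}

\begin{proof}
Put $P^{(n)}=n_*^{-1}\big(\sum_\om\pr^\om_{ny}\,I\,\pr^\om_{nx}\big)n_*$. Conjugation distorts graded maps subexponentially. So Lemma \ref{holder} gives $\|P^{(n')}-P^{(n)}\|\lesssim d(nx,ny)^\theta$ for $|n-n'|=1$. By Proposition \ref{nf}(c), $P^{(n)}$ converges in each closed subcone, and the limit satisfies \eqref{Pest}. The failure of any of the remaining identities, including multiplicativity, would be a graded map with exponentially decaying conjugates.
\end{proof}

The transport $P_{x,y}$ preserves all the ideals $\I^{S'}$. It therefore acts on $A^{S'}$ for every arc $S'$, and also on tangent spaces.

\begin{lemma}\label{base}
Let $S'\subset S$, and let $x,y$ be typical points on one leaf of $W^{S'}$. Then $A^S_x$ and $A^S_y$ are the same algebra of functions. For $\phi\in A^{S,\om}_x$, the function $\phi-P_{x,y}\phi$ is a sum of elements of the spaces $A^{S,\om-\sigma}_y$ with $0\ne\sigma\in\langle S'\rangle$.
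\end{lemma}

\begin{proof}
Take $r$ large and $n\in C_{S'}\cap\Z^2$. By Proposition \ref{nf}(b), the image under $(jn)_*$ of the leafwise $r$-jet of $\phi$ at $y$ has norm $\lesssim e^{-j\om(n)}$. So this jet has a component of weight $\om-\sigma$ only if $\sigma\le0$ on $C_{S'}$, that is, $\sigma\in\langle S'\rangle$.

Subtract from $\phi$ the extensions of these components. The remainder $\psi$ has zero $r$-jet at $y$. For $a\in C_S\cap\Z^2$, the function $(ja)_*\psi$ has $C^{r+1}$ norm $\lesssim e^{j|\om(a)|}$ on the local chart at $ja\,y$. Evaluating it along the orbit of any point of the leaf gives $\psi=0$.

Finally, the component of weight $\om$ depends on $\phi$ by a graded map whose conjugates are exponentially close to $I$. So it equals $P_{x,y}\phi$.
\end{proof}

Thus, for typical $y\in W^S(x)$, the transport on $A^S$ has the form $\phi\mapsto\phi\circ g_{x,y}^{-1}$. Here $g_{x,y}$ is a polynomial diffeomorphism of $W^S(x)$ with
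$$g_{x,y}(x)=y,\qquad g_{y,z}\,g_{x,y}=g_{x,z}.$$

Suppose that $\la$ is extreme in $S$, and put $V=S\setminus\la$. By Lemma \ref{base}, the functions with weights on the ray of $\la$ form a subalgebra that does not depend on the base point in the leaf. It defines a polynomial fibration $\pi$ of $W^S(x)$ over a quotient leaf. For typical $y$, the fiber through $y$ is $W^V(y)$, and $\pi$ maps $W^\la(y)$ bijectively onto the quotient. For typical $x'\in W^V(x)$, Lemma \ref{base} gives $P_{x,x'}\phi=\phi$ on this subalgebra. So \emph{the holonomy $W^\la(x)\to W^\la(x')$ along the fibers is the map induced by $P_{x,x'}$.}

\subsection{Leafwise measures and entropy}

We use the following standard facts \cite{LY,BRW}. Let $n\in C_S\cap\Z^2$ and $T=\a(n)$. There is a measurable partition $\xi$, which we call \emph{adapted} to $(n,S)$, such that:
\begin{itemize}
\item almost every atom $\xi(x)$ is a bounded neighborhood of $x$ in $W^S(x)$;
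\item $T\xi\ge\xi$, and the partitions $T^j\xi$ increase to the partition into points;
\item the atoms $(T^{-j}\xi)(x)$ exhaust the leaf.
\end{itemize}
The conditional measures fit together into Radon measures $\mu^S_x$ on the leaves. These are defined up to a scalar and are equivariant under $\a$. For $S'\subset S$, the partition $\xi^{S'}=\xi\vee W^{S'}$ is adapted to $(n,S')$.

The entropy $h(n,S)=H(T\xi\,|\,\xi)$ is finite and independent of $\xi$. By the product formula of Brown, Rodriguez Hertz and Wang \cite[\S13]{BRW},
\begin{equation}\label{entropy}
h(n,S)=\sum_{\la\in S}h(n,\la).
\end{equation}

Let $\sigma_S$ be the measure class of $d\mu^S_x(y)\,d\mu(x)$ on pairs $(x,y)$. It is symmetric. Let $\sigma_S*\sigma_{S'}$ be the class of pairs obtained by two successive steps. If a symmetric and transitive relation holds for $\sigma_S$-almost every pair, then it holds for all typical points on a common leaf, as one sees by passing through a third point.

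\begin{lemma}\label{info}
Let $\zeta\ge\xi$ be a measurable partition with $T\zeta=T\xi\vee\zeta$. If $H(T\xi\,|\,\zeta)=H(T\xi\,|\,\xi)$, then $\zeta=\xi$ mod $0$.
\end{lemma}

\begin{proof}
The chain rule gives $H(T^j\xi\,|\,\zeta)=jH(T\xi\,|\,\zeta)=H(T^j\xi\,|\,\xi)$. So, conditionally on $\xi$, the partition $\zeta$ is independent of every $T^j\xi$, and hence of itself.
\end{proof}

\section{Proofs}\label{proofs}

\subsection{Outline of the proof}

In Section \ref{IP} we prove an invariance principle that applies to infinite-dimensional objects such as leafwise measures. It replaces the isometric returns along Lyapunov hyperplanes used by Katok and Spatzier \cite{KaSp}, which are not available here.

In Sections \ref{prodsec} and \ref{homsec} we start from the local product structure of $\mu$ for $f$ and carry it across one Lyapunov line at a time. At each crossing the invariance principle shows that the leafwise measure of the crossing class is a Haar measure.

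In Section \ref{nilsec} we assemble the leafwise groups into one nilpotent group $N$. This gives an almost everywhere defined map from $N$ to the universal cover of $\La$.

In Section \ref{holsec} we show, by induction along a central series, that the algebraic holonomies of $N$ are the actual stable holonomies. This makes the map a homeomorphism. Section \ref{end} completes the proofs using the theorems of Benoist--Labourie and Rodriguez Hertz--Wang.

\subsection{An invariance principle}\label{IP}

We say that a regular element $a$ has \emph{product structure} if
$$\sigma_{S_a}*\sigma_{S_{-a}}\ll\mu\times\mu .$$
This property depends only on the Weyl chamber and is symmetric in $\pm a$. The element $n_0$ has it. Indeed, a Gibbs measure is locally equivalent to a product of measures on the stable and unstable sets \cite{Le}, so the stable and unstable holonomies are nonsingular.

If $a$ has product structure, and $\xi$ and $\eta$ are adapted to its stable and unstable foliations, then
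\begin{equation}\label{ac}
\text{the law of }(\xi(p),\eta(p))\text{ has a density with respect to its marginals' product.}
\end{equation}
To see this, choose $x\in\xi(p)$ and $w\in\eta(p)$ independently given $p$, and note that $(\xi(p),\eta(p))=(\xi(x),\eta(w))$.

Let $\B$ be a finite sum of bundles $A^{S,\om}$, and let $G$ be the product of the general linear groups of the summands. A \emph{field} is a measurable $\a$-invariant section $F$ of the bundle associated with $\B$ and a standard Borel $G$-space $Y$. It is \emph{parallel along} an arc $S'$ if $F(y)=P_{x,y}F(x)$ for typical $x,y$ on a common leaf of $W^{S'}$.

The next theorem is modeled on the invariance principle of Ledrappier \cite{L} and Avila--Viana \cite{AV}. Its proof is in the spirit of the entropy criterion for triviality of Poisson boundaries \cite{KV}.

\begin{theorem}\label{ip}
If $a$ has product structure, then every field parallel along $S_{-a}$ is parallel along $S_a$.
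\end{theorem}

\begin{proof}
Let $T=\a(a)$, let $\xi$ and $\eta$ be adapted to $(a,S_a)$ and $(-a,S_{-a})$, and put $h=H(T\xi\,|\,\xi)$. By Varadarajan's theorem \cite[Theorem 2.1.19]{Z}, we may assume that $Y$ is a compact metric space with a continuous action.

Choose graded frames that are parallel along the atoms of $\xi$. In these frames $F$ is a map $F^s$ into $Y$ with $F^s(Tx)=c(x)F^s(x)$, and $c$ is a $\xi$-measurable map into $G$. In frames parallel along the atoms of $\eta$ it is a map $F^u$, which is $\eta$-measurable by hypothesis. We have $F^s=\gamma F^u$ for a measurable map $\gamma$ into $G$.

Put $h'=H(T\xi\,|\,\xi\vee F^s)$. It suffices to prove $h'\ge h$. Indeed, Lemma \ref{info} then shows that $F^s$ is $\xi$-measurable, and iteration of $T$ extends the conclusion to whole leaves.

\smallskip
\emph{Step 1. We have $H(T^n\xi\,|\,\xi\vee T^n\eta)\ge nh-o(n)$.}
Let $\varrho$ be the density in \eqref{ac}, and let $\varrho_n$ be the corresponding density for $(\xi,T^n\eta)$. The conditional measure of $(T^n\xi)(x)$ given $\xi\vee T^n\eta$ equals
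$$\mu^\xi_x\big((T^n\xi)(x)\big)\,\varrho(T^{-n}x)/\varrho_n(x).$$
Since $\mu(\varrho_n<t)\le t$, the quantity $\varrho(T^{-n}x)/\varrho_n(x)$ is bounded in probability. By the ergodic theorem, $-\frac1n\log\mu^\xi_x((T^n\xi)(x))$ converges to a function with mean $h$. The claim follows from Fatou's lemma.

\smallskip
\emph{Step 2. Coding the cocycle.}
Let $c_j(x)\in G$ be the cocycle from $T^{-j}x$ to $x$. It is $T^j\xi$-measurable. Let $D\in G$ be the central element acting by $e^{-\om(a)}$ on the summand of weight $\om$. Then
$$F^s=D^nB_n\,F^u\circ T^{-n},\qquad B_n=D^{-n}c_n\,(\gamma\circ T^{-n}).$$
Fix $\e>0$. By \eqref{osel}, each of the events $\|B_n^{\pm1}\|\le e^{\e n}$ and $\|(D^{-j}c_j)^{\pm1}\|\le e^{\e n}$ has probability tending to $1$, uniformly in $j\le n$.

On the first event, let $\bar B_n$ be obtained by rounding the entries of $B_n$ to multiples of $e^{-5\e n}$. Elsewhere put $\bar B_n=1$. Then $\bar B_n$ takes at most $e^{C\e n}$ values. Put
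$$F'=D^n\bar B_n\,F^u\circ T^{-n}=u_nF^s,\qquad u_n=\bar B_nB_n^{-1}.$$
The map $F'$ is measurable with respect to $T^n\eta\vee\bar B_n$. So Step 1 gives
\begin{equation}\label{lower}
H(T^n\xi\,|\,\xi\vee F')\ge nh-C\e n-o(n).
\end{equation}

\smallskip
\emph{Step 3. An upper bound.}
Choose a finite partition $\Q$ of $Y$, with boundaries of zero $F^s_*\mu$-measure, such that $H(T\xi\,|\,\xi\vee\Q(F^s))\le h'+\e$. The map
$$c_j^{-1}F'=(c_j^{-1}u_nc_j)\,F^s\circ T^{-j}$$
is measurable with respect to $T^j\xi\vee F'$. Since $D$ is central, $\|c_j^{-1}u_nc_j-1\|\le e^{-\e n}$ with probability tending to $1$, uniformly in $j\le n$. Hence $\Q(c_j^{-1}F')=\Q(F^s\circ T^{-j})$ with probability tending to $1$. By Fano's inequality and invariance of $\mu$,
$$H(T^{j+1}\xi\,|\,T^j\xi\vee F')\le h'+\e+o(1).$$
Summing over $j<n$ and comparing with \eqref{lower} gives $h-C\e\le h'+\e$. As $\e$ is arbitrary, $h'\ge h$.
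\end{proof}

\subsection{Product structure of leafwise measures}\label{prodsec}

Let $\la$ be extreme in $S$, let $V=S\setminus\la$, and let $\pi$ be the fibration of Section \ref{prelim}. Denote by $Z(x)$ the measure $\pi_*\mu^\la_x$ on the quotient leaf, taken up to a scalar. We say that $(S,\la)$ is a \emph{product} if $Z$ is constant on the typical points of each leaf of $W^S$.

A typical point $y\in W^S(x)$ has coordinates $\pi(y)$ and $\rho(y)=W^\la(y)\cap W^V(x)$. If $(S,\la)$ is a product, then all conditional measures of $\mu^S_x$ on the level sets of $\rho$ are proportional. So $\mu^S_x=\mu^\la_x\times\mu^V_x$ in these coordinates, and
\begin{equation}\label{sigma}
\sigma_S=\sigma_\la*\sigma_V=\sigma_V*\sigma_\la .
\end{equation}
For homogeneous actions such a decomposition is due to Einsiedler and Katok \cite{EK}. We give two criteria for it. In both proofs $T=\a(n)$, and $\xi$ is adapted to $(n,S)$.

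\begin{lemma}\label{crit1}
If $Z$ is constant on the typical points of each leaf of $W^V$, then $(S,\la)$ is a product. In particular, if $\la$ is not essential, then $\sigma_S=\sigma_V$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the partition of the atoms of $\xi$ by the value of $Z$. Then $T\zeta=T\xi\vee\zeta$, and both $\xi^V$ and $\xi^\la$ refine $\zeta$. The conditional measures of the partitions $T^{-j}\zeta$ fit together into a measure $\hat\mu_x$ on $\{y\in W^S(x):Z(y)=Z(x)\}$. As above, it can be normalized so that $\hat\mu_x=\mu^\la_x\times\mu^V_x$. The ratio
$$q(x)=\frac{\hat\mu_x(\zeta(x))}{\mu^\la_x(\xi^\la(x))\ \mu^V_x(\xi^V(x))}$$
is finite, positive and independent of the normalizations.

Let $I_\zeta$, $I_\la$ and $I_V$ be the information functions of $T\xi$ given $\zeta$, $\xi^\la$ and $\xi^V$. They are integrable, and equivariance gives
$$I_\zeta-I_\la-I_V=\log q-\log q\circ T^{-1}.$$
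An integrable measurable coboundary has integral zero. Together with \eqref{entropy}, this gives
$$H(T\xi\,|\,\zeta)=h(n,\la)+h(n,V)=h(n,S).$$
So $\zeta=\xi$ by Lemma \ref{info}, and the first claim follows by iterating $T$. If $\la$ is not essential, then $Z(x)$ is the point mass at $\pi(x)$, which is constant along $W^V$.
\end{proof}

\begin{lemma}\label{crit2}
Suppose that $a$ has product structure, $\la\in S_a$, $V\subset S_{-a}$ and $\sigma_V=\sigma_{S_{-a}}$. Then $(S,\la)$ is a product.
\end{lemma}

\begin{proof}
Put $m_x=\pi_*\mu^\xi_x$. We first show that
\begin{equation}\label{dom}
\pi_*\mu_x^{\xi^\la}\ll m_x\qquad\text{for almost every }x.
\end{equation}
Let $\xi'$ be adapted to $(a,S_a)$. The argument for \eqref{ac} applies to the pair $(\xi',\xi^V)$. Since $\xi$ is a function of $\xi^V$, it follows that the law of $\xi^V$ given $\xi\vee\xi'$ is absolutely continuous with respect to its law given $\xi$. The latter law is $m_x$.

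At a typical point, the tangent spaces of $W^{S_a}$ and $W^S$ intersect in that of $W^\la$. So the two leaves intersect locally in a leaf of $W^\la$. Hence the typical points of an atom of $\xi\vee\xi'$ lie in countably many leaves of $W^\la$. The atoms of $\xi^\la\vee\xi'$ therefore have positive conditional measure both in $\xi\vee\xi'$ and in $\xi^\la$. This proves \eqref{dom}.

Apply the martingale convergence theorem to the density in \eqref{dom}. On the sets $\pi((T^j\xi^\la)(x))$, which shrink to a point, the normalized restrictions of $\pi_*\mu^\la_x$ and $m_x$ approach each other in total variation, for almost every $x$. Use this at the point $T^{j+l}x$, with $l$ fixed, and pull back by $T^{j+l}$. We find that on $\pi((T^{-l}\xi^\la)(x))$ the normalized restriction of
$$m^{(i)}_x=\pi_*\mu_x^{T^{-i}\xi}$$
converges in total variation to that of $\pi_*\mu^\la_x$ as $i\to\infty$, in probability with respect to $x$.

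Pass to a subsequence along which this holds almost everywhere for every $l$. Then $Z(x)$ is the limit, on bounded sets and up to scalars, of the measures $m^{(i)}_x$. Two typical points of one leaf of $W^S$ have the same $m^{(i)}$ for all large $i$. So they have the same $Z$.
\end{proof}

\subsection{Homogeneity of leafwise measures}\label{homsec}

Fix a class $\la$ and an arc $S$ containing it. Take $a\in C_S$, and let $\B_x$ be the sum of the spaces $A^{S,\om}_x$ with $|\om(a)|$ below a fixed large bound. Let $\U_x$ be the group of polynomial diffeomorphisms of $W^S(x)$ that act on $A^S_x$ as the identity plus terms lowering the weight by positive multiples of $\la$. It is a closed unipotent subgroup of $GL(\B_x)$, and it preserves $W^\la(x)$.

By Lemma \ref{base}, $g_{x,y}\in\U_x$ for typical $y\in W^\la(x)$. Let $\nu_x=\nu_x^{\la,S}$ be the image of $\mu^\la_x$ under $y\mapsto g_{x,y}$. Since $g_{x,y}(x)=y$, this is a Radon measure on $\operatorname{End}\B_x$, defined up to a scalar. Thus $\nu$ is a field in the sense of Section \ref{IP}.

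\begin{lemma}\label{side}
Let $V$ be one of the arcs $V^\pm$ of $\la$. If $(V\cup\la,\la)$ is a product, then $\nu$ is parallel along $V$.
\end{lemma}

\begin{proof}
Let $x,x'$ be typical points on one leaf of $W^V$. The holonomy $W^\la(x)\to W^\la(x')$ takes $\mu^\la_x$ to a multiple of $\mu^\la_{x'}$. So for $\mu_x^\la$-almost every $y$, both $y$ and its image $y'\in W^V(y)$ are typical. It suffices to show that $P_{x,x'}$ conjugates $g_{x,y}$ to $g_{x',y'}$.

Let $R_{y,x}:A^S_y\to A^S_x$ be the identity map of the algebra of functions, so that $g_{x,y}$ acts as $R_{y,x}P_{x,y}$. The four points lie on one leaf of $W^{V\cup\la}$, so $P_{y,y'}P_{x,y}=P_{x',y'}P_{x,x'}$. Hence we must show, for each $\om$, that
$$\Delta=P_{x,x'}R_{y,x}-R_{y',x'}P_{y,y'}$$
vanishes on $A^{S,\om}_y$.

The components of $\Delta$ lower the weight by $t\la$ with $0\le t\le t_0$, where $t_0$ depends only on $\om$. Choose $r_0$ so that all the weight spaces involved are determined by $r_0$-jets. Next choose a large $r$ with $r+1-r_0>t_0$, and let $\theta=\theta(r)$. Finally choose $n\in C_{V\cup\la}\cap\Z^2$ so close to the direction of $\ker\la$ that
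$$t_0|\la(n)|<\kappa:=\theta\,\big|\max_{\chi\in V}\chi(n)\big| .$$

Let $\Delta_j$ be the conjugate of $\Delta$ by $(jn)_*$. It is given by the same formula at the images of the four points under $\a(jn)$. The two pairs on $W^\la$-leaves are then at distance $\lesssim e^{j\la(n)}$. By Proposition \ref{nf}(b), we may replace each map $R$ by the operation of taking the $r_0$-jet of a Taylor polynomial of degree $r$, with an error $\lesssim e^{j(r+1-r_0)\la(n)}$. This operation depends on the two points in a Lipschitz way. So \eqref{Pest}, applied along $V$, gives
$$\|\Delta_j\|\lesssim e^{j(r+1-r_0)\la(n)}+e^{-j\kappa}.$$
A nonzero component of $\Delta$ would give $e^{jt_0\la(n)}\lesssim\|\Delta_j\|$. This contradicts the choice of $r$ and $n$.
\end{proof}

\begin{proposition}\label{rotation}
For every class $\la$, both pairs $(V^\pm\cup\la,\la)$ are products. If $\la$ is essential, then all the fields $\nu^{\la,S}$ are parallel along $V^+$, $V^-$ and $\la$.
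\end{proposition}

\begin{proof}
For classes that are not essential this is Lemma \ref{crit1}. Move through the Weyl chambers from $n_0$ to $-n_0$, crossing each Lyapunov line once. We show inductively that each chamber has product structure, and we prove the proposition for a class when its line is crossed.

Let $a$ have product structure, and let $b$ lie in the next chamber. If no essential class changes sign, then the classes $\sigma_{S_{\pm a}}$ do not change, by Lemma \ref{crit1}. Otherwise exactly one essential class $\la$ changes sign. \emph{This is where the TNS assumption enters.} Replacing $a,b$ by $-a,-b$ if necessary, and naming the sides suitably, we have
$$S_a=V^+\cup\la,\qquad S_{-b}=V^-\cup\la .$$
The arcs $S_{-a}$ and $S_b$ differ from $V^-$ and $V^+$ at most by a class that is not essential. So $\sigma_{S_{-a}}=\sigma_{V^-}$ and $\sigma_{S_b}=\sigma_{V^+}$.

By Lemma \ref{crit2}, $(V^-\cup\la,\la)$ is a product. By Lemma \ref{side}, the fields $\nu^{\la,S}$ are parallel along $V^-$, and hence along $S_{-a}$. By Theorem \ref{ip}, they are parallel along $S_a=V^+\cup\la$.

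In particular, $P$ preserves $\mu^\la$ up to a scalar along $V^+$. Since $P$ induces the holonomy along $W^{V^+}$, Lemma \ref{crit1} shows that $(V^+\cup\la,\la)$ is a product. Now \eqref{sigma} gives
$$\sigma_{S_b}*\sigma_{S_{-b}}=\sigma_{V^+}*\sigma_\la*\sigma_{V^-}=\sigma_{S_a}*\sigma_{S_{-a}}.$$
So $b$ has product structure.
\end{proof}

An arc with extreme class $\la$ lies in one of the arcs $V^\pm\cup\la$, so it is also a product. Consequently, if $\la_1,\dots,\la_m$ are the essential classes of an arc $S$ in circular order, then
\begin{equation}\label{access}
\sigma_S=\sigma_{\la_1}*\dots*\sigma_{\la_m}.
\end{equation}
By the TNS assumption, each $\la_i$ is equal to a given essential class $\la$ or lies in one of its arcs $V^\pm$. So the fields $\nu^{\la,S}$ are parallel along every arc.

\begin{proposition}\label{groups}
For typical $x$ and every arc $S$ there is a simply connected nilpotent group $N^S_x$ of polynomial diffeomorphisms of $W^S(x)$ with the following properties.

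{\rm(a)} The orbit map $g\mapsto x\cdot g:=g(x)$ is a closed embedding, and it takes the Haar measure to a measure equivalent to $\mu^S_x$. Its differential identifies the Lie algebra with a graded subspace $\n^S_x=\bigoplus_{\la\in S}\n^\la_x$ of $T_xM$. The maps $\delta_t$ act by automorphisms. For $S'\subset S$, the subgroup with Lie algebra $\n^{S'}_x$ is identified with $N^{S'}_x$ by restriction.

{\rm(b)} The action, and the transport between typical points along any arc, induce isomorphisms of these groups. Moreover $n(x\cdot g)=nx\cdot n_*g$.

{\rm(c)} If $y=x\cdot g$ is typical, then $y\cdot P_{x,y}h=x\cdot(gh)$ for all $h\in N^S_x$.
\end{proposition}

\begin{proof}
Let $\la\in S$ be essential, let $y\in W^\la(x)$ be typical, and put $g=g_{x,y}$. Since $g_{y,z}=g_{x,z}g^{-1}$, we have $\nu_y\propto\nu_xg^{-1}$. Since $\nu$ is parallel along $\la$, we also have $\nu_y\propto g\nu_xg^{-1}$. So $g\nu_x\propto\nu_x$. Thus $\nu_x$ is carried by the closed subgroup
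$$N^{\la,S}_x=\{g\in\U_x:\ g\nu_x\propto\nu_x\},$$
and it is equivalent to the Haar measure of this subgroup.

The orbit map is injective on a set of full Haar measure, so the stabilizer of $x$ is trivial. Elements of $C_\la$ contract $\U_x$ exponentially. By Poincar\'e recurrence, the distance from the identity to the other components of $N^{\la,S}_x$ cannot be finite, so the group is connected. Its Lie algebra is an invariant subbundle, hence graded. These groups are parallel along every arc, because $\nu$ is.

Let $\la_1,\dots,\la_m$ be as in \eqref{access}, and let $\Sigma=N^{\la_1,S}_x\cdots N^{\la_m,S}_x$. The map $(g_1,\dots,g_m)\mapsto g_1\cdots g_m(x)$ commutes with the $\delta_t$ and has injective differential at the origin. So it is a closed embedding.

Along $W^S(x)$, the transport $P_{x,y}$ acts on diffeomorphisms as conjugation by $g_{x,y}$. So if $y'$ is obtained from $y$ by $P_{x,y}h$, with $h\in N_x^{\la,S}$, and both points are typical, then $g_{x,y'}=g_{x,y}h$. By \eqref{access}, it follows that $g_{x,y}\in\Sigma$ for $\mu^S_x$-almost every $y$, and that $\mu^S_x$ is equivalent to the image of the product of the Haar measures.

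Taking one more step gives $gh\in\Sigma$ for almost all $g\in\Sigma$ and $h\in N^{\la,S}_x$. Since $\Sigma$ is closed, this holds for all $g$ and $h$. So $\Sigma$ is a group, and we call it $N^S_x$. It has a contracting automorphism, hence it is nilpotent.

For all typical $y\in W^S(x)$ we have $g_{x,y}=g_{y,z}^{-1}g_{x,z}$ for almost every $z$. The closure of the support of $z\mapsto g_{y,z}$ is therefore $N^S_xg_{x,y}^{-1}$. It contains the identity, so $g_{x,y}\in N^S_x$, which gives (c). The other statements follow from the construction.
\end{proof}

If $S$ is a disjoint union of arcs $S'$ and $S''$, then the multiplication $N^{S'}\times N^{S''}\to N^S$ commutes with the $\delta_t$. So it is a polynomial isomorphism in exponential coordinates.

\subsection{Construction of a nilpotent group}\label{nilsec}

Write $\La^s(y)=\La\cap W^s_f(y)$ and $\La^u(y)=\La\cap W^u_f(y)$. The leafwise measures of a Gibbs measure have full support in these sets. So for typical $x$,
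$$\La^s(x)=x\cdot N^\s_x,\qquad \La^u(x)=x\cdot N^\u_x .$$
By the local product structure, all local stable and unstable sets of $\La$ are homeomorphic to open subsets of these groups. Thus \emph{$\La$ is a compact topological manifold} with two complementary topological foliations. It is connected because $f$ is mixing. Its leaves are simply connected, because iteration takes any compact subset of a leaf into a small disc. Let $\tilde\La$ be the universal cover. We use the same notation for lifted objects.

\begin{proposition}\label{nil}
For typical $x$ there is a simply connected nilpotent group $N_x$, with Lie algebra $\n^\s_x\oplus\n^\u_x$, that contains all the $N^S_x$ as subgroups. The maps $\delta_t$, the action and the transports between typical points induce isomorphisms of these groups. For $s\in N^\s_x$ and $u\in N^\u_x$ put
$$\Theta_x(su)=(x\cdot s)\cdot P_{x,x\cdot s}u\ \in\tilde\La .$$
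Then for almost every $g\in N_x$ there is a graded isomorphism $P_g:N_x\to N_y$, where $y=\Theta_x(g)$, such that
\begin{equation}\label{affine}
\Theta_y(P_gh)=\Theta_x(gh)\qquad\text{for almost every }h\in N_x.
\end{equation}
\end{proposition}

\begin{proof}
We use paths along the leaves, as in \cite{KNT,SV,DSVX}. A \emph{word} $(g_1,\dots,g_m)$, with $g_i\in N^{S_i}_x$, defines a path in $\tilde\La$ from $x$. At the $i$-th step we transport $g_i$ along the path already constructed and apply it to the current point. For typical $x$ and Haar-almost every word of a given type, all the vertices are typical. Such a word has an endpoint and a total transport. By Proposition \ref{groups}(b,c), neither changes if two consecutive letters lying in one $N^S_x$ are replaced by their product.

For regular $a$ put $\Omega_a=N^{S_a}_x\times N^{S_{-a}}_x$. When we pass to an adjacent chamber, at most one essential class $\la$ changes sides. The rule
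$$(g_1v,g_2)\longleftrightarrow(g_1,vg_2),\qquad v\in N^\la_x,$$
is a polynomial isomorphism between the two spaces. It commutes with the $\delta_t$ and preserves the endpoint and the transport almost everywhere. Visiting each chamber once, counterclockwise, we identify every $\Omega_a$ with $\Omega=N^\s_x\times N^\u_x$. Let $o$ be the origin of $\Omega$, and let $\Theta:\Omega\to\tilde\La$ be the endpoint map.

\smallskip
\emph{Claim. Let $\om_1,\om_2:\R^l\to\Omega$ be polynomial maps that take $0$ to $o$ and are submersions at $0$. If $\Theta\circ\om_1=\Theta\circ\om_2$ almost everywhere, then $\om_1=\om_2$.}

By the theorems of Lusin and Lebesgue, for typical $x$ there is a set $E\subset N^\s_x$, of density one at the identity, on which the parametrizations $u\mapsto\Theta(s,u)$ of the unstable leaves are equicontinuous at $u=1$. By the local product structure, $\Theta$ is injective on the part of $E\times N^\u_x$ near $o$. So $\om_1=\om_2$ on a set of positive measure, and the claim follows.

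\smallskip
For $g\in N^S_x$ define transformations of $\Omega$ by
$$\LL(g)(g_1,g_2)=(gg_1,g_2),\qquad \RR(g)(g_1,g_2)=(g_1,g_2g).$$
The first formula is written in some $\Omega_a$ with $S\subset S_a$, and the second in some $\Omega_a$ with $S\subset S_{-a}$. For almost all $g$ and $\om$, the points $\Theta(\LL(g)\om)$ and $\Theta(\RR(g)\om)$ are the endpoints of the words $(g,\om)$ and $(\om,g)$, and the transports agree as well. By the claim, $\LL(g)$ and $\RR(g)$ do not depend on $a$, and every $\LL(g)$ commutes with every $\RR(g')$.

For $v\in N^\la_x$, the word with the single nontrivial letter $v$ is preserved by all the identifications. So $\LL(v)o=\RR(v)o$. Since $(s,u)=\LL(s)\RR(u)o$, the group generated by the maps $\LL$ is transitive on $\Omega$, and so is the group generated by the maps $\RR$.

Two commuting transitive groups are the left and right translations of one group structure. This structure, with identity $o$, is $N_x$. Its multiplication $(s,u)\,\om=\LL(s)\LL(u)\om$ is polynomial, each $N^S_x$ is a subgroup, and \eqref{affine} holds with $P_g$ the total transport. The construction uses only the groups $N^S_x$ and their inclusions, so it is preserved as stated. Finally, $\delta_{n_0}$ is a hyperbolic automorphism, so $N_x$ is nilpotent by Jacobson's theorem \cite{J}.
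\end{proof}

\subsection{Algebraic holonomies and stable holonomies}\label{holsec}

So far $\Theta_x$ is only measurable. For $s\in N^\s_x$ and $u\in N^\u_x$, define $k_s(u)\in N^\u_x$ by $su\in k_s(u)N^\s_x$. For typical $y=x\cdot s$ define the \emph{algebraic holonomy}
$$k_{x,y}:\La^u(y)\to\La^u(x),\qquad k_{x,y}(y\cdot P_{x,y}u)=x\cdot k_s(u).$$
It is a polynomial isomorphism in exponential coordinates, and $k_{x,y}k_{y,z}=k_{x,z}$. The degrees of these maps, and of the changes of base point in a leaf, are bounded by an invariant function of $x$, hence by a constant. The map $f$ is linear in exponential coordinates.

Let $d^s$ and $d^u$ be the distances in the stable and unstable manifolds of $f$. Diameters below refer to $d^u$. We say that $k_{x,y}$ \emph{is a holonomy} on a connected set $E\ni y$ if $d^s(w,k_{x,y}w)$ is finite and locally bounded on $E$. Applying a high power of $f$, we see that $k_{x,y}$ then agrees, near each point of $E$, with a germ of the stable holonomy. In particular it agrees with the local stable holonomy on every connected subset of $E$ containing $y$ on which the latter is defined.

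Compactness of $\La$ gives the following facts.
\begin{enumerate}
\item[(i)] For every $R$ there is $\delta>0$ such that, if $d^s(x,y)\le\delta$, the local holonomy is defined on the $R$-ball of $\La^u(y)$ and moves points by at most $1$.
\item[(ii)] For every $b$, the local holonomies over stable distance at most $b$ are defined on balls of a uniform radius and are equicontinuous.
\item[(iii)] For every $b$ there is $b'$ with the following property. For every $\delta>0$, any two points of $\La$ with $d^s\le b$ are joined by a $\delta$-chain in their leaf $\La^s$, of diameter at most $b'$, whose number of steps depends only on $b$ and $\delta$.
\end{enumerate}
For (iii), use a power of $f$ to bring the two points into one local leaf. The local leaves are equicontinuous images of finitely many discs.

Refine the upper central series of $N_x$, using a fixed order of the classes, to a central series
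$$1=Z_0\subset Z_1\subset\dots\subset Z_c=N_x$$
of graded subgroups such that the weights of each quotient lie in one class. This series is preserved by the action and by the transports. Put $U_i=Z_i\cap N^\u$ and $\F_i(y)=y\cdot U_i$. Since $Z_i$ is normal and $Z_i=U_i(Z_i\cap N^\s)$, the map $k_{x,y}$ takes $\F_i(y)$ onto $\F_i(x)$. We will prove by induction:

\smallskip
$(H_i)$\quad \emph{for typical $x,y$ on one stable leaf, $k_{x,y}$ is a holonomy on $\F_i(y)$.}
\smallskip

A \emph{polynomial map at $y$} is a map $p(v)=y\cdot\exp q(v)$ from $\R^{\dim U_i}$ to $\F_i(y)$, where $q$ is a polynomial with $q(0)=0$. Let $B_t$ be the ball of radius $t$ about the origin. The point of the next two lemmas is that the bounds do not depend on the typical points.

\begin{lemma}\label{remez}
Assume $(H_i)$. For all $D,t,R$ there is $R'$ with the following property. If $y$ is typical, $p$ is a polynomial map at $y$ of degree at most $D$, and $\diam p(B_t)\le1$, then $\diam p(B_R)\le R'$.
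\end{lemma}

\begin{proof}
Choose finitely many compact discs in the unstable leaves of typical points $x_1,\dots,x_l$, so that every $y\in\La$ is within stable distance $1$ of a point $z=x_j\cdot u$ of one of them. Holonomies are nonsingular, so $z$ is typical for almost every $y$. Fix a basis of the Lie algebra of $U_i$ at each $x_j$, and put
$$\eta_y(v)=k_{y,z}\big(x_j\cdot(u\exp v)\big).$$
This is a polynomial isomorphism onto $\F_i(y)$, and it and its inverse have bounded degree.

By $(H_i)$ and (ii), there is $t_0>0$ such that on $B_{t_0}$ the maps $\eta_y$ are compositions of local holonomies with maps from a compact family of embeddings. So the restrictions $\eta_y|_{B_{t_0}}$ and their inverses are equicontinuous. Hence for every $t_1\in(0,t_0]$ there is $\e>0$ such that a connected subset of $\F_i(y)$ containing $y$, of diameter at most $\e$, lies in $\eta_y(B_{t_1})$.

Choose $m$, depending only on $\e$, so that $\diam f^{-m}p(B_t)\le\e$. The polynomial $\eta_{f^{-m}y}^{-1}\circ f^{-m}\circ p$ maps $B_t$ into $B_{t_1}$, and its degree is bounded independently of $m$. All norms on a finite-dimensional space of polynomials are equivalent. So it maps $B_R$ into $B_{t_0}$, provided $t_1$ is small in terms of $D,t,R$. Thus $f^{-m}p(B_R)$ has bounded diameter, and so does $p(B_R)$.
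\end{proof}

\begin{lemma}\label{bound}
Assume $(H_i)$. For all $D,b,R$ and every modulus of continuity $\varpi$ there is $\Phi$ with the following property. Let $x,y$ be typical with $d^s(x,y)\le b$, and let $p$ be a polynomial map at $y$ of degree at most $D$ with $\diam p(B_t)\le\varpi(t)$ for small $t$. Then $d^s(w,k_{x,y}w)\le\Phi$ for all $w\in p(B_R)$.
\end{lemma}

\begin{proof}
Let $y'$ be typical with $d^s(y',y)\le b'+1$. By $(H_i)$ and (ii), the polynomial map $k_{y',y}\circ p$ takes a ball of uniform radius to a set of diameter at most $1$. By Lemma \ref{remez}, $\diam k_{y',y}\,p(B_R)\le R'$, with $R'$ independent of $y'$.

Take $\delta$ from (i) for the radius $R'$. Typical points are dense in $\La^s(y)$. So by (iii) there is a $\delta$-chain of typical points $y=y_0,\dots,y_m=x$, all within distance $b'+1$ of $y$, with $m$ bounded. By $(H_i)$, the map $k_{y_{j+1},y_j}$ is the local holonomy on $k_{y_j,y}\,p(B_R)$, so it moves these points by at most $1$. We may take $\Phi=m$.
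\end{proof}

\begin{proposition}\label{induction}
The statement $(H_i)$ holds for every $i$.
\end{proposition}

\begin{proof}
The statement $(H_0)$ is trivial. Assume $(H_i)$. If the class of $Z_{i+1}/Z_i$ lies in $\s$, then $U_{i+1}=U_i$ and there is nothing to prove. Otherwise it is an essential class $\chi\in\u$, and $U_{i+1}=QU_i$ with $Q=Z_{i+1}\cap N^\chi$.

The property in $(H_{i+1})$ is symmetric and transitive in $x,y$. So by \eqref{access} it suffices to prove it for $\sigma_\la$-almost every pair $x$, $y=x\cdot s$, where $\la\in\s$ is essential and $s\in N^\la_x$. By the TNS assumption, $\la$ and $\chi$ lie in a common arc $S$.

For $u\in Q$ write $su=u's'$ in $N^S_x$, with $u'=k_s(u)\in N^{S\cap\u}_x$ and $s'\in N_x^{S\cap\s}$. Put
$$w=x\cdot(su)=y\cdot P_{x,y}u,\qquad z=x\cdot u'=k_{x,y}(w).$$
For almost all $x,s,u$, the points $w$ and $z$ are typical. Indeed, write $x=x_0\cdot g$ with $x_0$ typical and $g\in N^S_{x_0}$, and note that $gsu$ and $gu'$ are Haar distributed for fixed $s$ and $u$.

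Fix such $x$ and $s$. The path $t\mapsto x\cdot(u'\exp(t\log s'))$ joins $z$ to $w$ in $W^{S\cap\s}(z)\subset W^s_f(z)$. It depends smoothly on $u$ in the fixed manifold $W^S(x)$. So $d^s(z,w)$ is bounded when $u$ ranges over a compact set.

The four points lie on one leaf of $W^S$, so the transports between them are compatible. Also $k_s(uv)=u'k_{s'}(v)$ for $v\in N^\u_x$. Hence $k_{z,w}=k_{x,y}$.

Apply Lemma \ref{bound} to the pair $z,w$ and the maps
$$p_u(v)=y\cdot P_{x,y}(u\exp v),\qquad \exp v\in U_i .$$
These maps have a common modulus of continuity when $u$ ranges over a compact set. So the function $d^s(\,\cdot\,,k_{x,y}\,\cdot\,)$ is bounded, uniformly on compact sets, on a dense subset of $\F_{i+1}(y)$. The relation $d^s\le\Phi$ is closed and $k_{x,y}$ is continuous. So $k_{x,y}$ is a holonomy on all of $\F_{i+1}(y)$.
\end{proof}

\begin{proposition}\label{homeo}
For typical $x$, the map $\Theta_x$ agrees almost everywhere with a homeomorphism $N_x\to\tilde\La$. This homeomorphism takes the cosets $gN^\s_x$ and $gN^\u_x$ to the stable and unstable leaves, and the Haar measure class to the class of the lift of $\mu$.
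\end{proposition}

\begin{proof}
We use $(H_c)$, for which $\F_c(y)=\La^u(y)$. The sets $\eta_y(B_{t_0})$ from the proof of Lemma \ref{remez} now contain balls of a uniform radius in $\La^u(y)$. So for $m=m(R)$, the image of $B_{t_0}$ under $f^m\circ\eta_{f^{-m}y}$ contains the $R$-ball about $y$. By Lemma \ref{bound}, there is $\Phi(b,R)$ such that, for typical $x,y$ with $d^s(x,y)\le b$, the holonomy $k_{x,y}$ moves the points of this ball by at most $\Phi(b,R)$.

Now let $x,y$ be arbitrary points of one stable leaf, and continue the holonomy germ along a path in $\La^u(y)$. On any compact interval where the continuation exists, it is approximated by holonomies between typical pairs. So the stable displacement is bounded in terms of $d^s(x,y)$ and the diameter of the path. By (ii), the continuation exists along the whole path. Since the leaves are simply connected, every holonomy germ extends to a homeomorphism of entire unstable leaves.

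Fix $x\in\tilde\La$. For $y\in\La^s(x)$ and $z\in\La^u(x)$, let $\Pi(y,z)\in\La^u(y)$ be the image of $z$ under the holonomy taking $x$ to $y$. Then $\Pi$ is a local homeomorphism. It maps each set $\{y\}\times\La^u(x)$ bijectively onto an unstable leaf. It maps each set $\La^s(x)\times\{z\}$ bijectively onto a stable leaf, the inverse being given by the same construction based at $z$. So every connected product neighborhood in $\tilde\La$ is evenly covered, cf.\ \cite{BH}. Hence $\Pi$ is a homeomorphism $\La^s(x)\times\La^u(x)\to\tilde\La$.

For typical $x$ and almost every $s$, the statement $(H_c)$ gives
$$\Theta_x(su)=\Pi\big(x\cdot s,\ x\cdot k_s(u)\big).$$
The right side is the required homeomorphism. The claim on measure classes follows from Proposition \ref{groups}(a) and the local product structure of $\mu$.
\end{proof}

\subsection{Proofs of Theorems \ref{basic} and \ref{main}}\label{end}

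We assume that $\La$ is not a point, and we now write $\Theta_x$ for the homeomorphism of Proposition \ref{homeo}.

\smallskip
\emph{The topological conjugacy.}
By \eqref{affine}, for almost every $y$ the map $\Theta_x^{-1}\Theta_y$ is a graded isomorphism followed by a left translation. Passing through a third point, we see that this holds for any two typical points of $\tilde\La$. For a deck transformation $\gamma$ and a lift $\tilde f$ we have
$$\gamma\,\Theta_x=\Theta_{\gamma x},\qquad \tilde f\,\Theta_x=\Theta_{\tilde fx}\circ f_* .$$
So, in the coordinates $\Theta_x$, the deck group and $\tilde f$ act on $N=N_x$ by affine maps whose linear parts preserve $N^\s$ and $N^\u$.

This gives $\La$ a $C^\infty$ structure in which $f$ and the two foliations are $C^\infty$. The connection on $N$ for which left invariant fields are parallel descends to an $f$-invariant $C^\infty$ connection on $\La$. The map $f$ commutes with the exponential map of this connection, and its iterates shrink the exponential images of the unit stable discs uniformly to points. So some power of $Df$ contracts the stable bundle. In the same way some power of $Df^{-1}$ contracts the unstable bundle. Hence $f$ is a transitive Anosov diffeomorphism in the new structure.

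Benoist and Labourie \cite{BL} proved that a transitive Anosov diffeomorphism with $C^\infty$ foliations that preserves a $C^\infty$ connection is conjugate to a hyperbolic automorphism of an infranilmanifold. A homeomorphism commuting with such an automorphism is affine \cite{W}; see also \cite[\S2]{RHW}. So the conjugacy takes the whole $\Z^k$ action on $\La$ to an affine action.

\smallskip
\emph{Absence of rank one factors.}
A rank one factor is a nontrivial algebraic factor, of a nilmanifold covering $\La$, on which a finite index subgroup acts through a cyclic group \cite{RHW}. Suppose that there is one. Then some nonzero element $a$ of our subgroup $\Z^2$ has a lift that preserves a nonconstant continuous function $\psi$ on this finite cover.

The function $\psi$ is constant on the orbits $x\cdot N^\la_x$ whenever $\la(a)\ne0$. By the TNS assumption, at most one essential class vanishes at $a$. So by \eqref{access}, $\psi$ is constant on typical stable leaves or on typical unstable leaves. These leaves are dense in the cover, which is a contradiction. This completes the proof of Theorem \ref{basic}.

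\smallskip
\emph{The smooth conjugacy.}
In the setting of Theorem \ref{main}, the manifold $M$ is a basic set of $f$, and both measures in (2) are $\a$-invariant Gibbs measures. By Theorem \ref{basic}, $M$ is homeomorphic to an infranilmanifold, and $\a$ is topologically conjugate to an affine action without rank one factors.

Rodriguez Hertz and Wang \cite[Theorem 1.1]{RHW} proved the following. Let a $C^\infty$ action of $\Z^k$, $k\ge2$, on an infranilmanifold with a possibly exotic smooth structure contain an Anosov element. If its linearization has no rank one factor, then the action is $C^\infty$ conjugate to its linearization. This applies to $\a$ and completes the proof of Theorem \ref{main}. \qed

\end{document}
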